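\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat\ZZ}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
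\title{A Doubly Logarithmic Bound for the Number of Exceptional Primes of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-CM elliptic curve over a number field $K$, and let $s$ be the number of primes at which $j_E$ is not integral. We prove unconditionally that the mod $p$ Galois representation of $E$ is surjective for all but $O_K(\log\log(s+16))$ primes $p$. Over $\QQ$, the number of such primes is uniformly bounded as soon as one place carries a fixed proportion of the height of $j_E$.

The proof rests on an effective height bound for rational points on modular curves of composite level, including the curves $X_{ns}^+(n)$. When $n$ is squarefree with $k$ prime factors, we construct exponentially many (in $k$) independent rational $2$-torsion points on the Jacobian. The corresponding double covers give a form of Runge's method that allows doubly exponentially many non-integral places.
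\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, with absolute Galois group $\Gal_K$, and let $E/K$ be an elliptic curve without complex multiplication over $\overline K$. The Galois action on the $n$-torsion of $E$ is described by a representation
\[
\rho_{E,n}\colon \Gal_K\to \GL_2(\ZZ/n\ZZ).
\]
Call a prime $p$ \defi{exceptional} for $E$ if the image of $\rho_{E,p}$ does not contain $\SL_2(\FF_p)$. For $p$ unramified in $K$, this just says that $\rho_{E,p}$ is not surjective. Serre \cite{Ser72} showed that $E$ has finitely many exceptional primes, and asked whether they are bounded in terms of $K$. If so, their number is also bounded in terms of $K$. Both assertions are open, even for $K=\QQ$.

Isogeny estimates bound the number of exceptional primes by $O_K(\log h/\log\log h)$, where $h=h(j_E)$ is the logarithmic height of the $j$-invariant. Our main theorem gains almost a full logarithm, and replaces the height by a number of primes. Let $c_K$ be the $2$-rank of the class group of $K$.

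\begin{thm}[Number of exceptional primes]\label{T:main}
There is an effectively computable absolute constant $C$ with the following property. Let $E/K$ be a non-CM elliptic curve, and let $s$ be the number of primes of $K$ at which $j_E$ is not integral. Then $E$ has at most
\[
C\log\big(d+c_K+\log(s+3)\big)
\]
exceptional primes $p>60d+1$.
\end{thm}

For fixed $K$, the number of exceptional primes is therefore $O(\log\log h)$ as $h\to\infty$. It is also $O(\log\log\log N_E)$ as the norm $N_E$ of the conductor tends to infinity. Over $\QQ$ we obtain in addition a bound that is independent of $s$.

\begin{thm}\label{T:oneplace}
There is an effectively computable absolute constant $C$ with the following property. Let $0<\theta\le 1$, and let $E/\QQ$ be a non-CM elliptic curve such that $\log|j_E|_v\ge\theta\, h(j_E)$ for some place $v$ of $\QQ$. Then $E$ has at most $C\log\log(16/\theta)$ exceptional primes.
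\end{thm}

These theorems do not answer Serre's question. They bound the number of exceptional primes and not their size, and the bound of Theorem \ref{T:main} is not uniform in $E$.

\subsection{Modular curves}
We deduce both theorems from a height bound on the modular curves $X_G$ attached to the following groups.

\begin{defn}
Let $n$ be a product of $k\ge 10$ distinct primes, all at least $5$. A subgroup $G\subseteq\GL_2(\ZZ/n\ZZ)$ is \defi{admissible} if $G=\prod_{p\mid n}G_p$, where each $G_p\subseteq \GL_2(\FF_p)$ is a Borel subgroup or the normalizer of a split or non-split Cartan subgroup.
\end{defn}

For $j\in K$ and a place $v$ of $K$, put
\[
\lambda_v=\begin{cases}\log\max(|j|_v,1)&v\text{ finite},\\ \log\max(|j|_v,e)&v\text{ infinite},\end{cases}
\qquad h_v=\frac{[K_v:\QQ_v]}{d}\lambda_v,
\]
and define
\begin{equation}\label{E:nu}
\Lambda=\sum_v h_v,\qquad \nu=\frac{\Lambda^2}{\sum_v h_v^2}.
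\end{equation}
Then $\max(1,h(j))\le\Lambda\le h(j)+1$. The number $\nu$ measures how many places share the height of $j$. If $j$ is non-integral at $s$ primes, the Cauchy--Schwarz inequality gives $1\le\nu\le d+s$.

\begin{thm}\label{T:height}
There is an effectively computable absolute constant $A$ with the following property. Let $G\subseteq\GL_2(\ZZ/n\ZZ)$ be admissible, and let $P\in X_G(K)$ have $j$-invariant $j\notin\{0,1728,\infty\}$. If
\begin{equation}\label{E:condition}
\log_2(2\nu)\le 2^{k-2}-d(k+3)-c_K,
\end{equation}
then $h(j)\le\Lambda\le n^A\nu$.
\end{thm}

Runge's method on $X_G$ requires $d+s$, or more precisely the number of infinite and non-integral places, to be smaller than the number of Galois orbits of cusps \cite{BP1}. It says nothing about $X_{ns}^+(n)$ over $\QQ$, where the cusps form one orbit. We get around this by passing to \'etale covers, which are supplied by the next result.

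\begin{thm}\label{T:torsion}
Let $G\subseteq\GL_2(\ZZ/n\ZZ)$ be admissible and let $J_G$ be the Jacobian of $X_G$. Then
\[
\dim_{\FF_2}J_G(\QQ)[2]\ge 2^{k-2}.
\]
\end{thm}

\subsection{Example: twenty non-split primes}
Take $K=\QQ$ and $X_G=X_{ns}^+(n)$, where $n$ is a product of $20$ distinct primes $p\ge5$. The right side of \eqref{E:condition} equals $262121$. So every non-cuspidal rational point whose $j$-invariant has $s<2^{262120}$ primes in its denominator satisfies $h(j)\le n^A(s+1)$. The bound does not depend on which primes these are.

\subsection{Motivation}
Mazur's Program B asks for the rational points on all modular curves. Zywina \cite{Zyw} and Karabiyik \cite{Kar} arrange the curves $X_G$ over $\QQ$ into families $\mathscr F(\mathcal G,B)$ of abelian twists, in which $B=G\cap\SL_2(\Zhat)$ is fixed. By \cite{Kar}, finitely many families cover each genus. The program proposed there begins with Serre's question and ends with the study of rational points in these families. Theorem \ref{T:main} restricts the rational points of all members of a family at once.

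\begin{cor}\label{C:families}
Let $G\subseteq\GL_2(\Zhat)$ be open, with $\det G=\Zhat^\times$ and $-I\in G$. Let $r$ be the number of primes dividing the level of $G\cap\SL_2(\Zhat)$. If $X_G$ has a non-cuspidal non-CM rational point whose $j$-invariant has $s$ primes in its denominator, then $r\ll\log\log(s+16)$.
\end{cor}

\subsection{Related results}
Over $\QQ$, the work of Serre, Mazur \cite{Maz78} and Bilu and Parent \cite{BP2} reduces Serre's question to the curves $X_{ns}^+(p)$. Quadratic Chabauty has settled some of these curves, most recently those with $19\le p\le31$ \cite{BMV}. A conditional description of the rational points on all modular curves is given in \cite{DHNS}.

Masser and W\"ustholz \cite{MW} bounded the exceptional primes by a power of the height. Le Fourn \cite{LF} and Furio \cite{Fur} give explicit bounds of this kind for their product. Under GRH, Larson and Vaintrob \cite{LV} bound the product in terms of the conductor.

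Our proof uses several earlier ideas. The comparison of a Runge-type upper bound for the height with an isogeny estimate is due to Bilu and Parent \cite{BP2}. Levin \cite{Lev} observed that Runge's method can be applied on an \'etale cover when the Jacobian has much rational torsion and few bad primes. Proposition \ref{P:balance} is a quantitative case of the decomposition theorem of Sprind\v zuk and Bombieri, see \cite{Bom,BM}, and its non-vanishing step follows Mahler \cite{Mah}. Our use of norm relations is modelled on the theory of cyclotomic units \cite{Sin}, and the bounded denominator argument in Lemma \ref{L:independent} is that of Kubert and Lang \cite{KL}. For cuspidal groups of non-split Cartan curves, see also \cite{Car}.

\subsection{Notation}
Absolute values $|\cdot|_v$ extend the usual ones on $\QQ$. We write $\omega(m)$ for the number of prime factors of $m$, and $\mu$ for the M\"obius function. Points of $\PP^1(\ZZ/m\ZZ)$ are row vectors, and matrices act on them from the right. Constants implied by $O(\cdot)$ and $\ll$ without a subscript are absolute and effectively computable. From \S\ref{S:background} to \S\ref{S:height}, we fix an admissible group $G\subseteq\GL_2(\ZZ/n\ZZ)$.

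\subsection{Overview of the paper}
Section \ref{S:background} collects facts about modular functions. In \S\ref{S:units}, we construct at least $2^{k-2}$ functions $w_m$ on $X_G$ that are independent modulo squares, but whose values at a rational point have even valuation away from $6n$. Many products of these values must then be squares, so the point lifts to many double covers. Each lift attaches a sign to every place at which the point is near a cusp. In \S\ref{S:covers}, we show that these signs split the height into two nearly equal parts. In \S\ref{S:height}, orthogonality of characters shows that so many even splittings force the height to be small. The applications are in \S\ref{S:primes}.

\section{Modular Functions}\label{S:background}

We refer to \cite[Chapter 6]{Shi} and \cite[\S3]{Zyw} for this material. Put $\zeta_n=e^{2\pi i/n}$, $q=e^{2\pi i\tau}$ and $t=q^{1/n}$. Let $\mathcal F_n$ be the field of modular functions for $\Gamma(n)$ whose expansion lies in $\QQ(\zeta_n)((t))$. We identify a function with its expansion.

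The group $\GL_2(\ZZ/n\ZZ)$ has a right action $*$ on $\mathcal F_n$. Matrices of determinant $1$ act by composition, and $\begin{psmallmatrix}1&0\\0&a\end{psmallmatrix}$ acts on coefficients by $\zeta_n\mapsto\zeta_n^a$. The extension $\mathcal F_n/\QQ(j)$ is Galois with group $\GL_2(\ZZ/n\ZZ)/\{\pm I\}$, and $\mathcal F_n^G=\QQ(X_G)$.

Let $R_n$ be the integral closure of $\QQ[j]$ in $\mathcal F_n$. It consists of the functions that are holomorphic on the upper half-plane, and their expansions have bounded denominators \cite[Theorem 3.52]{Shi}. Let $\calO_n\subseteq R_n$ be the ring of those $f$ with $f*g\in\ZZ[\zeta_n]((t))$ for all $g$. Its elements are integral over $\ZZ[j]$.

\subsection{Specialization}
Let $K$ be any field of characteristic $0$, and let $P\in X_G(K)$ satisfy $j(P)\notin\{0,1728,\infty\}$. Evaluation at $P$ extends to a homomorphism $\phi\colon R_n\to\overline K$. If $E/K$ has $j$-invariant $j(P)$, then for a suitable basis of $E[n]$ we have
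\begin{equation}\label{E:galois}
\sigma(\phi(f))=\phi\big(f*\rho_{E,n}(\sigma)^{\mathsf T}\big),\qquad \rho_{E,n}(\sigma)^{\mathsf T}\in G,
\end{equation}
for all $\sigma\in\Gal_K$ and $f\in R_n$. Conversely, if the transposed image of $\rho_{E,n}$ lies in $G$, then $j_E$ comes from a point of $X_G(K)$.

\begin{lemma}\label{L:local}
Let $K_v$ be $\CC$ or a complete discretely valued field of characteristic $0$. Fix an embedding of $\QQ(\zeta_n)$ in $\overline K_v$, the usual one if $K_v=\CC$. Let $\phi\colon R_n\to\overline K_v$ be a homomorphism with $j_0=\phi(j)\in K_v$, and assume that $|j_0|_v>1$ if $K_v\ne\CC$. Then there are $g_v\in\GL_2(\ZZ/n\ZZ)$ and $t_v\in\overline K_v$ with $t_v^n\in K_v$ such that
\[
\phi(f)=(f*g_v)(t_v)\qquad\text{for all }f\in R_n.
\]
If $K_v\neq\CC$, then $|t_v|_v^{-n}=|j_0|_v$. If $K_v=\CC$, then $|t_v|<e^{-\pi/n}$ and $\log|t_v|^{-n}=\log\max(|j_0|,e)+O(1)$.
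\end{lemma}
\begin{proof}
Let $t_v$ be an $n$-th root of the Tate parameter of $j_0$. If $K_v=\CC$, take instead $t_v=e^{2\pi i\tau/n}$, with $\tau$ in the standard fundamental domain and $j(\tau)=j_0$. Evaluation at $t_v$ is a homomorphism $R_n\to\overline K_v$ that agrees with $\phi$ on $\QQ[j]$. The Galois group permutes such homomorphisms transitively.
\end{proof}

\section{Modular Units and Rational $2$-Torsion}\label{S:units}

\subsection{Eta quotients}
For $m\mid n$ with $\omega(m)\ge3$, define
\[
u_m(\tau)=\prod_{a\mid m}\eta(a\tau)^{r_a},\qquad r_a=3\mu(m/a).
\]
We have $\sum r_a=0$ and $\prod a^{r_a}=1$. The sums $\sum ar_a$ and $\sum(m/a)r_a$ equal $\pm3\prod_{p\mid m}(p-1)$, which is divisible by $24$. By Newman's criterion \cite{New}, $u_m$ is a modular function for $\Gamma_0(m)$.

Since $u_m$ has rational coefficients, it is fixed by every matrix that is upper triangular modulo $m$. So $u_m*g$ depends only on the point $x\in\PP^1(\ZZ/m\ZZ)$ given by the bottom row of $g$. We denote this function by $u_{m,x}$. It satisfies
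\[
u_{m,x}*g=u_{m,xg}.
\]

Let $\calU$ be the multiplicative group of series
\[
\zeta t^{2e}(1+z),\qquad \zeta^n=1,\quad e\in\ZZ,\quad z\in t\ZZ[\zeta_n][[t]].
\]
For a nonzero series $f$, let $c_m(f)$ be the coefficient of $q^{1/m}$ in $\frac qf\frac{df}{dq}$.

\begin{lemma}\label{L:eta}
Let $m\mid n$ with $\omega(m)\ge4$.
\begin{enumerate}[label=(\roman*)]
\item Let $p\mid m$. The product of the $u_{m,x}$ over any fibre of $\PP^1(\ZZ/m\ZZ)\to\PP^1(\ZZ/(m/p)\ZZ)$ is $1$.
\item Every $u_{m,x}$ lies in $\calU$. In particular, it is a unit of $\calO_n$.
\item We have $c_m(u_{m,x})=-3\zeta_m^b/m$ if $x=(1:b)$, and $c_m(u_{m,x})=0$ for all other $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $m=pm'$ with $p$ prime, so that $u_m(\tau)=u_{m'}(p\tau)/u_{m'}(\tau)$.

(i) The fibres are permuted transitively, so it is enough to treat the fibre over $(0:1)$. The product is then the norm of $u_m$ from $\Gamma_0(m)$ to $\Gamma_0(m')$, namely
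\[
u_{m'}(\tau)^{-p-1}\,u_{m'}(p\tau)\prod_{b=0}^{p-1}u_{m'}\Big(\frac{\tau+b}p\Big).
\]
We have $u_{m'}=q^e\prod_{a\mid m'}\prod_{i\ge1}(1-q^{ai})^{3\mu(m'/a)}$ with $e\in\ZZ$. The factor $q^e$ contributes $\zeta_p^{ep(p-1)/2}=1$. The other factors cancel, because $\prod_b(1-\zeta_p^{abi}q^{ai/p})$ equals $1-q^{ai}$ if $p\nmid i$ and $(1-q^{ai/p})^p$ if $p\mid i$.

(ii) Write $u_{m,x}=u_m\circ\gamma$ with $\gamma\in\SL_2(\ZZ)$. By the transformation law of $\eta$, this is a constant multiple of a product
\begin{equation}\label{E:etaproduct}
\prod_{a\mid m}\eta\Big(\frac{\alpha_a\tau+\beta_a}{\delta_a}\Big)^{r_a},\qquad \alpha_a\delta_a=a.
\end{equation}
So the series divided by its leading term lies in $1+t\ZZ[\zeta_n][[t]]$.

To find the leading term, write $\begin{psmallmatrix}p&0\\0&1\end{psmallmatrix}\gamma=\gamma'\begin{psmallmatrix}\alpha&\beta\\0&\delta\end{psmallmatrix}$ with $\gamma'\in\SL_2(\ZZ)$ and $\{\alpha,\delta\}=\{1,p\}$. The lower left entries of $\gamma$ and $\gamma'$ differ by the factor $\alpha$, so they have the same greatest common divisor with $m'$. As $m'$ is squarefree, $\gamma\infty$ and $\gamma'\infty$ are the same cusp of $X_0(m')$. Thus $\gamma'\in\Gamma_0(m')\gamma\begin{psmallmatrix}1&l\\0&1\end{psmallmatrix}$ for some $l\in\ZZ$. Putting $f=u_{m'}\circ\gamma$, we obtain
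\[
u_m(\gamma\tau)=f\Big(\frac{\alpha\tau+\beta}\delta+l\Big)\Big/f(\tau).
\]
The expansion of $f$ begins with a multiple of $q^{e/m'}$ for some $e\in\ZZ$. Hence the leading term of $u_m\circ\gamma$ is an $m$-th root of unity times $q^{e(p-1)/m'}$ or $q^{e(1-p)/m}$. Both are even powers of $t$.

(iii) The function $u_{m,(1:b)}=u_m(-1/(\tau+b))$ is a constant multiple of $\prod_a\eta((\tau+b)/a)^{r_a}$, and only $a=m$ contributes to $c_m$. For any other $x$, the first coordinate is divisible by some $p\mid m$. Then $u_{m,x}$ is invariant under $\tau\mapsto\tau+m/p$, so it is a series in $q^{p/m}$.
\end{proof}

\subsection{Functions on $X_G$}
For each $p\mid n$, there is a nonempty proper subset $\Sigma_p\subset\PP^1(\FF_p)$ that every element of $G_p$ either preserves or sends to its complement. For a Borel subgroup, take the fixed point. For the normalizer of a split Cartan subgroup, take the stable pair of points. The normalizer of a non-split Cartan subgroup preserves an anisotropic binary quadratic form up to scalars, and we take the points at which this form is a square.

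Let $\chi_p\colon G\to\{\pm1\}$ be the character whose kernel preserves $\Sigma_p$. After conjugating $G$, we may assume that $(1:0)\in\Sigma_p$ and $(1:1)\notin\Sigma_p$. Put $\Sigma_m=\prod_{p\mid m}\Sigma_p$ and $\chi_m=\prod_{p\mid m}\chi_p$. Define
\[
\calD=\{m\mid n:\ \omega(m)\ge4,\ m\equiv1\bmod4\}.
\]
Since $k\ge10$, we have
\begin{equation}\label{E:count}
|\calD|\ge2^{k-1}-\sum_{i=0}^3\binom ki\ge2^{k-2}.
\end{equation}

\begin{defn}
For $m\in\calD$ and $\psi\subseteq\calD$, put
\[
W_m=\prod_{x\in\Sigma_m}u_{m,x},\qquad w_m=W_m+2+W_m^{-1}=\frac{(1+W_m)^2}{W_m},\qquad w_\psi=\prod_{m\in\psi}w_m.
\]
\end{defn}

By Lemma \ref{L:eta}(i), replacing one set $\Sigma_p$ by its complement inverts the product defining $W_m$. Hence
\begin{equation}\label{E:equivariance}
W_m*g=W_m^{\chi_m(g)}\qquad(g\in G),
\end{equation}
and so $w_m\in\calO_n^G$. Also $w_m\neq0$, since $W_m\in\calU$ and $-1\notin\calU$.

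\begin{lemma}\label{L:independent}
If $\psi\subseteq\calD$ is nonempty, then $w_\psi$ is not a square in $\CC(X_G)$.
\end{lemma}
\begin{proof}
Otherwise $W=\prod_{m\in\psi}W_m$ equals $f^2$, where $f$ is a modular function for $\Gamma(n)$. Since $W\in\calU$, the coefficients of $f$ lie in $\QQ(\zeta_n)$ and the leading one is a root of unity. So $f\in R_n$, and $f$ has bounded denominators. Gauss's lemma now shows that its coefficients are integral. Therefore $c_m(W)=2c_m(f)$ lies in $2\ZZ[\zeta_n,1/n]$ for every $m$.

Choose $m\in\psi$ maximal for divisibility. For any other $m'\in\psi$, the function $W_{m'}$ is a series in $q^{1/m'}$, so $c_m(W_{m'})=0$. Lemma \ref{L:eta}(iii) and the Chinese remainder theorem give
\[
c_m(W)=-\frac3m\sum_{(1:b)\in\Sigma_m}\zeta_m^b=-\frac3m\prod_{p\mid m}\vartheta_p,
\]
where $\vartheta_p$ is the sum of a nonempty proper subset of the $p$-th roots of unity. Each $\vartheta_p$ is nonzero in $\ZZ[\zeta_p]/2$. Their product is then nonzero in $\ZZ[\zeta_n]/2=\bigotimes_{p\mid n}\ZZ[\zeta_p]/2$, a contradiction.
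\end{proof}

\subsection{Valuations}
The congruence $m\equiv1\bmod4$ is used in the next proof. It prevents ramification at the elliptic points.

\begin{prop}\label{P:even}
Let $K$ be a field of characteristic $0$ with a discrete valuation $\ord_v$ such that $\ord_v(6n)=0$. Let $P\in X_G(K)$ with $j(P)\notin\{0,1728,\infty\}$, and let $m\in\calD$. If $w_m(P)\ne0$, then $\ord_v w_m(P)$ is even.
\end{prop}
\begin{proof}
Without changing the value group, we may assume that $K$ is complete and has algebraically closed residue field $\kappa$. In particular, $K$ contains the $n$-th roots of unity. Take $\phi$ and $E$ as in \eqref{E:galois}, and put $W=\phi(W_m)$. Thus $w_m(P)=(1+W)^2/W$.

Suppose that $j(P)$ is not integral, and take $t_v$ as in Lemma \ref{L:local}. The field $K'=K(t_v)$ has odd degree over $K$. By Lemma \ref{L:eta}(ii), $W$ is an even power of $t_v$ times a unit of $K'$. So $w_m(P)$ has even valuation in $K'$, and hence in $K$.

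Suppose that $j(P)$ is integral. Then all the $\phi(u_{m,x})$ are units, and $E$ has potentially good reduction. The group $\Gal_K$ acts on $E[n]$ through automorphisms of the reduced curve \cite[\S2]{ST}. The transposed image is therefore generated by a matrix $\gamma\in G$ of determinant $1$, with $\gamma^3=\pm I$ or $\gamma^2=-I$. If $\chi_m(\gamma)=1$, then $W$ is a unit of $K$ by \eqref{E:equivariance}, and we are done. So assume that $\chi_m(\gamma)=-1$, which forces $\gamma^2=-I$. We will show that $W$ reduces to $1$. Then $w_m(P)$ reduces to $4$ and is a unit.

Let $L_p$ be the group of elements of degree zero in $\ZZ[\PP^1(\FF_p)]$, and let $L=\bigotimes_{p\mid m}L_p$. The matrix $\gamma$ acts on these lattices through a group $C_2$ of order two. We claim that $L$ has a basis permuted by $\gamma$.

If $p\equiv1\bmod4$, then $\gamma$ has a fixed point $x_0\in\PP^1(\FF_p)$, and it permutes the basis $[x]-[x_0]$ of $L_p$. If $p\equiv3\bmod4$, then $\gamma$ has no fixed point. Choose representatives $x_0,x_1,\dots$ of its orbits. The basis
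\[
[x_0]-[x_0\gamma],\qquad [x_i]-[x_0],\qquad[x_i\gamma]-[x_0\gamma]\qquad(i\ge1)
\]
shows that $L_p$ is the sum of the sign module and a free $\ZZ[C_2]$-module. An even number of the primes dividing $m$ are $3$ modulo $4$, and the tensor product of a free $\ZZ[C_2]$-module with any lattice is free. This proves the claim.

The group $L\otimes\kappa^\times$ consists of the functions $\PP^1(\ZZ/m\ZZ)\to\kappa^\times$ whose product over each fibre in Lemma \ref{L:eta}(i) is $1$. So the reductions of the $\phi(u_{m,x})$ define an element $\xi\in L\otimes\kappa^\times$. Since $\Gal_K$ acts trivially on $\kappa$, equation \eqref{E:galois} shows that $\gamma$ fixes $\xi$. By the claim, $\xi$ is a sum of terms $\ell\otimes z$ with $\ell\gamma=\ell$.

Let $\pi\colon L\to\ZZ$ be the sum of the coordinates indexed by $\Sigma_m$. We have $\pi(\ell\gamma)=\chi_m(\gamma)\pi(\ell)=-\pi(\ell)$, so $\pi$ vanishes on the fixed vectors. The reduction of $W$ is $(\pi\otimes1)(\xi)$, which is therefore $1$.
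\end{proof}

\begin{proof}[Proof of Theorem \ref{T:torsion}]
Apply Proposition \ref{P:even} to the generic point of $X_G$ and to each valuation of $\CC(X_G)/\CC$. It gives $\operatorname{div}(w_m)=2D_m$, where $D_m$ is a divisor defined over $\QQ$. The classes of the $D_m$ in $J_G(\QQ)[2]$ are linearly independent by Lemma \ref{L:independent}. Now use \eqref{E:count}.
\end{proof}

\section{Points on the Double Covers}\label{S:covers}

\subsection{Branches at the cusps}
Since $n$ is odd, each $n$-th root of unity $\zeta$ has a unique square root $\zeta^{1/2}$ that is again an $n$-th root of unity. The formula
\[
\sqrt{\zeta t^{2e}(1+z)}=\zeta^{1/2}t^e\sum_{i\ge0}\binom{1/2}iz^i\ \in\ t^e\,\ZZ[\zeta_n][[t/4]]
\]
defines a homomorphism on $\calU$. It commutes with $t\mapsto\zeta_nt$ and with the Galois action on coefficients. For $\psi\subseteq\calD$ and $g\in\GL_2(\ZZ/n\ZZ)$, put
\[
y_{\psi,g}=\prod_{m\in\psi}\Big(\sqrt{W_m*g}+\frac1{\sqrt{W_m*g}}\Big).
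\]
This is a square root of $w_\psi*g$. By \eqref{E:equivariance}, it depends only on $\psi$ and the coset $Gg$.

From now on $K$ is a number field and $P\in X_G(K)$ has $j(P)\notin\{0,1728,\infty\}$. We use the notation of \eqref{E:nu} for $j(P)$. Let $\calV$ consist of the infinite places and of the finite places with $|j(P)|_v>|4|_v^{-n}$. Only places above $2$ contribute to the height outside $\calV$, and
\begin{equation}\label{E:omitted}
\sum_{v\notin\calV}h_v\le n\log4.
\end{equation}
For each $v\in\calV$, fix an embedding $\overline K\to\overline K_v$ and choose $g_v$ and $t_v$ as in Lemma \ref{L:local}. The series $y_{\psi,g_v}$ converges at $t_v$. For finite $v$ this holds because $|t_v|_v<|4|_v$. For infinite $v$ it holds because $W_m*g_v$ has no zero or pole in $0<|t|<1$. The value $y_{\psi,g_v}(t_v)$ is a square root of $w_\psi(P)$.

\begin{prop}\label{P:balance}
Let $\psi\subseteq\calD$ be nonempty, and let $y\in K$ satisfy $y^2=w_\psi(P)$. Let $\calV_y$ be the set of $v\in\calV$ such that $y=y_{\psi,g_v}(t_v)$. Then
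\[
\sum_{v\in\calV_y}h_v\le\frac\Lambda2+n^{O(1)}\Lambda^{1/2}.
\]
\end{prop}

The rest of this section proves the proposition.

\subsection{A basis of the function field}
Let $M=[\GL_2(\ZZ/n\ZZ):G]\le n^2$. By Lemma \ref{L:independent}, adjoining $Y$ with $Y^2=w_\psi$ to $\QQ(X_G)$ gives a field $\mathcal L$ of degree $2M$ over $\QQ(j)$. Its $2M$ embeddings over $\QQ(j)$ are the maps
\[
\iota_g^\pm\colon\mathcal L\to\QQ(\zeta_n)((t)),\qquad f\mapsto f*g\quad(f\in\QQ(X_G)),\qquad Y\mapsto\pm y_{\psi,g},
\]
where $g$ runs through $G\backslash\GL_2(\ZZ/n\ZZ)$. We evaluate elements of $R_n^G[Y]$ at $P$ by setting $Y(P)=y$.

\begin{lemma}\label{L:basis}
There are a positive integer $D\le n^{O(1)}$ and a basis $f_1=1,f_2,\dots,f_{2M}$ of $\mathcal L/\QQ(j)$, contained in $\calO_n^G[Y]$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every $\iota_g^\pm(f_i)$ lies in $q^{-D}\ZZ[\zeta_n][[t/4]]$, converges for complex $t$ with $0<|t|<1$, and is bounded by $e^D$ on $|t|=e^{-\pi/n}$.
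\item For every finite place $v$, we have $|f_i(P)|_v\le e^{D\lambda_v}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The conjugates of $j(n\tau)$ over $\QQ(j)$ are the functions $j((\alpha\tau+\beta)/\delta)\in\calO_n$ with $\alpha\delta=n$. They are permuted like the points of $\PP^1(\ZZ/n\ZZ)$, so only scalar matrices fix all of them. They therefore generate an extension of $\QQ(j)$ of degree at most $n^3$ that contains $\QQ(X_G)$. This extension is spanned by the monomials of degree less than $n^3$ in these functions. Summing the $G$-translates of each monomial gives a spanning set of $\QQ(X_G)$. From it and the constant $1$, select a basis $f_1=1,\dots,f_M$. Put $f_{M+i}=f_iY$.

The circle $|t|=e^{-\pi/n}$ corresponds to $\operatorname{Im}\tau=1/2$. There the point $\tau'=(\alpha\tau+\beta)/\delta$, with $\alpha\delta\mid n$, has imaginary part between $1/(2n)$ and $n/2$. Hence $\log|j(\tau')|\le n^{O(1)}$ and $\big|\log|\eta(\tau')|\big|\le n^{O(1)}$. The constant in front of \eqref{E:etaproduct} has absolute value $1$ by Lemma \ref{L:eta}(ii). Each $\iota_g^\pm(f_i)$ is built from $n^{O(1)}$ such factors, their inverses and their square roots, and all of them have order $O(n)$ in $q$. This gives (i).

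For (ii), note that $f_i^2\in\calO_n^G$ and that all its conjugates have a pole of order at most $2D$ in $q$. If $\lambda_v=0$, use integrality over $\ZZ[j]$. If $\lambda_v>0$, use Lemma \ref{L:local}.
\end{proof}

\subsection{An auxiliary function}

\begin{lemma}\label{L:pade}
Let $T\ge1$ be an integer and put $B=\lfloor T/2\rfloor+2MD$. There is a function
\[
F=\sum_{i=1}^{2M}\sum_{l=0}^Ba_{il}\,j^lf_i,\qquad a_{il}\in\ZZ,\qquad |a_{il}|\le\exp(n^{O(1)}T^2),
\]
such that $F(P)\neq0$ and $\iota_g^+(F)\in q^{T-B}\QQ(\zeta_n)[[t]]$ for every $g$.
\end{lemma}
\begin{proof}
Put $x=1/j=q+\cdots$. For $a=(a_i)\in\QQ[x]^{2M}$, write $F_a=\sum a_i(x)f_i$ and $\deg a=\max_i\deg a_i$. Consider the $\QQ[x]$-module
\[
\mathcal N=\{a\in\QQ[x]^{2M}:\ \iota_g^+(F_a)\in q^T\QQ(\zeta_n)[[t]]\text{ for all }g\}.
\]

We first bound its codimension. The matrices $\begin{psmallmatrix}1&*\\0&*\end{psmallmatrix}$ act on expansions as the Galois group of $\QQ(\zeta_n)((t))$ over $\QQ((q))$. Let $\mathcal A$ be the space of maps
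\[
G\backslash\GL_2(\ZZ/n\ZZ)\to\QQ(\zeta_n)((t))
\]
that are equivariant for this group. By Galois descent, $\mathcal A$ has dimension $M$ over $\QQ((q))$. The maps with values in $\QQ(\zeta_n)[[t]]$ form a free $\QQ[[q]]$-module $\mathcal A_0$ of rank $M$. Our square root commutes with this Galois group, so $g\mapsto\iota_g^+(F_a)$ belongs to $q^{-D}\mathcal A_0$. Thus $\mathcal N$ is the kernel of a map to $q^{-D}\mathcal A_0/q^T\mathcal A_0$, and its codimension $\delta$ is at most $M(T+D)$.

Since $\mathcal N$ contains $x^{T+D}\QQ[x]^{2M}$, it is free of rank $2M$, and the determinant of any basis is a nonzero constant times $x^\delta$. Choose a basis for which the sum of the degrees is least. Its leading coefficient vectors are linearly independent, since otherwise one degree could be lowered. So its degrees add up to $\delta$.

Let $a\in\mathcal N$ be nonzero of degree $b$. The function $j^bF_a$ is nonzero and integral over $\QQ[j]$. Its norm is a nonzero polynomial in $j$, which has order at most $0$ in $q$. Computing the norm with the embeddings $\iota_g^\pm$ gives
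\[
M(T-b)-M(b+D)\le0,
\]
that is, $b\ge(T-D)/2$. Each vector of our basis therefore has degree at most
\[
M(T+D)-(2M-1)(T-D)/2\le T/2+2MD.
\]

The basis matrix is invertible at $x(P)\ne0$, and $(f_i(P))_i$ is not the zero vector because $f_1=1$. So some basis vector $a$ has $F_a(P)\neq0$. The function $j^BF_a$ has all the required properties, except that its coefficients are rational numbers of unknown size.

The vanishing conditions on the $\iota_g^+(F)$ are linear equations in the $2M(B+1)\le n^{O(1)}T$ unknowns $a_{il}$. By Lemma \ref{L:basis}(i) and Cauchy's estimate, their coefficients have denominators dividing $4^{n(T+D)}$ and absolute values at most $\exp(n^{O(1)}T)$. The same holds for the conjugates of these coefficients, which are obtained by changing $g$. Clear denominators, multiply by the powers of $\zeta_n$ and take traces. This gives an equivalent system over $\ZZ$ with coefficients bounded by $\exp(n^{O(1)}T)$. By Cramer's rule, its rational solutions are spanned by integer vectors with entries bounded by $\exp(n^{O(1)}T^2)$. At least one of these vectors gives $F(P)\ne0$.
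\end{proof}

\subsection{Proof of Proposition \ref{P:balance}}
Take $F$ as in Lemma \ref{L:pade}. We estimate $F(P)\in K^\times$ at every place.

For every finite $v$, Lemma \ref{L:basis}(ii) gives
\[
\log|F(P)|_v\le(B+D)\lambda_v.
\]
If moreover $v\in\calV_y$, then $F(P)=\iota_{g_v}^+(F)(t_v)$. This series lies in $q^{-B-D}\ZZ[\zeta_n][[t/4]]$ and has order at least $T-B$ in $q$. As $|t_v/4|_v<1$, we get
\[
\log|F(P)|_v\le-(T-B)\lambda_v-n(T+D)\log|4|_v.
\]

For infinite $v$, we have $F(P)=\iota_{g_v}^+(F)(t_v)$ if $v\in\calV_y$, and $F(P)=\iota_{g_v}^-(F)(t_v)$ otherwise. The functions $q^{B-T}\iota_{g_v}^+(F)$ and $q^{B+D}\iota_{g_v}^-(F)$ are holomorphic on $|t|\le e^{-\pi/n}$, and bounded by $\exp(n^{O(1)}T^2)$ on the boundary. The maximum principle and Lemma \ref{L:local} give
\[
\log|F(P)|_v\le n^{O(1)}T^2+\begin{cases}-(T-B)\lambda_v&v\in\calV_y,\\ (B+D)\lambda_v&v\notin\calV_y.\end{cases}
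\]

Put $\Lambda_y=\sum_{v\in\calV_y}h_v$. By the product formula,
\[
0\le-(T-B)\Lambda_y+(B+D)(\Lambda-\Lambda_y)+n^{O(1)}T^2.
\]
Hence
\[
\Lambda_y\le\frac{B+D}{T+D}\Lambda+n^{O(1)}T\le\frac\Lambda2+n^{O(1)}\Big(\frac\Lambda T+T\Big).
\]
Take $T=\lceil\Lambda^{1/2}\rceil$.\qed

\section{The Height Bound}\label{S:height}

\begin{proof}[Proof of Theorem \ref{T:height}]
Suppose first that $w_m(P)=0$ for some $m\in\calD$. Apply Proposition \ref{P:balance} with $\psi=\{m\}$ and $y=0$. Here $\calV_y=\calV$, so \eqref{E:omitted} gives $\Lambda-n\log4\le\Lambda/2+n^{O(1)}\Lambda^{1/2}$. Thus $\Lambda\le n^{O(1)}$, as required. We may therefore assume that every $w_m(P)$ is nonzero.

Let $S$ consist of the infinite places of $K$ and those dividing $6n$, so that $|S|\le d(k+3)$. The classes in $K^\times/K^{\times2}$ with even valuation outside $S$ form an extension of the $2$-torsion of the $S$-class group by the $S$-units modulo squares. This space has dimension at most $d(k+3)+c_K$. By Proposition \ref{P:even}, it contains the class of each $w_m(P)$.

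Regard the subsets of $\calD$ as a vector space over $\FF_2$, and consider the subspace
\[
\Psi=\{\psi\subseteq\calD:\ w_\psi(P)\in K^{\times2}\}.
\]
By \eqref{E:count} and \eqref{E:condition},
\begin{equation}\label{E:Psi}
|\Psi|\ge2^{\,2^{k-2}-d(k+3)-c_K}\ge2\nu.
\end{equation}

Choose $\alpha_m\in\overline K$ with $\alpha_m^2=w_m(P)$. For $v\in\calV$, define signs $\epsilon_v(m)$ by
\[
\alpha_m=\epsilon_v(m)\,y_{\{m\},g_v}(t_v).
\]
For $v\notin\calV$, put $\epsilon_v(m)=1$. Then $\epsilon_v(\psi)=\prod_{m\in\psi}\epsilon_v(m)$ is a character of $\Psi$.

Let $\psi\in\Psi$ be nonempty. The element $y=\prod_{m\in\psi}\alpha_m$ is a square root of $w_\psi(P)$, so it lies in $K$. The set $\calV_{\pm y}$ consists of the $v\in\calV$ with $\epsilon_v(\psi)=\pm1$. Applying Proposition \ref{P:balance} to both $y$ and $-y$, and using \eqref{E:omitted}, we obtain
\[
\Big|\sum_v\epsilon_v(\psi)h_v\Big|\le n^{O(1)}\Lambda^{1/2}.
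\]
For $\psi=\emptyset$, the same sum equals $\Lambda$. By orthogonality of characters,
\[
\frac{\Lambda^2}\nu=\sum_vh_v^2\le\sum_{\epsilon_v=\epsilon_{v'}\text{ on }\Psi}h_vh_{v'}
=\frac1{|\Psi|}\sum_{\psi\in\Psi}\Big(\sum_v\epsilon_v(\psi)h_v\Big)^2\le\frac{\Lambda^2}{|\Psi|}+n^{O(1)}\Lambda.
\]
Together with \eqref{E:Psi}, this gives $\Lambda\le n^{O(1)}\nu$.
\end{proof}

\section{Exceptional Primes}\label{S:primes}

Let $E/K$ be a non-CM elliptic curve. Let $\mathcal B$ be the set of primes $p\ge5$ for which the image of $\rho_{E,p}$ lies in a Borel subgroup. Let $\mathcal C$ be the set of those for which it lies in the normalizer of a Cartan subgroup. Any other exceptional prime $p\ge5$ has projective image $A_4$, $S_4$ or $A_5$ \cite[\S2]{Ser72}, and this forces $p\le60d+1$, see \cite[\S1.1]{LF}. So it is enough to bound $|\mathcal B|$ and $|\mathcal C|$.

We use the following weak form of Le Fourn's isogeny estimate \cite[Theorem 5.2]{LF}. If $N$ is the product of the primes in $\mathcal B$, or of those in $\mathcal C$, then
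\begin{equation}\label{E:isogeny}
N\ll(d\Lambda)^4,
\end{equation}
where $\Lambda$ is attached to $j_E$ by \eqref{E:nu}. The estimate is stated there with the stable Faltings height, which is $O(\Lambda)$.

\subsection{Comparing two levels}
We apply Theorem \ref{T:height} to a small proportion of the exceptional primes, and use all of them to bound $\Lambda/\nu$ from below.

\begin{lemma}\label{L:compare}
Let $\mathcal P\subseteq\mathcal B\cup\mathcal C$ be a set of primes with product $N$. If $\Lambda/\nu\gg N^{1/4}/d^2$, then
\[
|\mathcal P|\ll\log\big(d+c_K+\log(3\nu)\big).
\]
\end{lemma}
\begin{proof}
Let $k\ge10$ be the least integer satisfying \eqref{E:condition}. Then $k\ll\log(d+c_K+\log(3\nu))$. We may assume that $A\ge1$ and that $r=|\mathcal P|\ge8Ak$. Let $n$ be the product of the $k$ smallest primes in $\mathcal P$, so that $n\le N^{k/r}$. The invariant $j_E$ comes from a point of $X_G(K)$ for some admissible $G\subseteq\GL_2(\ZZ/n\ZZ)$. Theorem \ref{T:height} gives
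\[
N^{1/4}/d^2\ll\Lambda/\nu\le n^A\le N^{1/8}.
\]
Hence $5^r\le N\ll d^{16}$, and $r\ll\log(2d)$.
\end{proof}

\subsection{Cartan and Borel primes}

\begin{prop}\label{P:cartan}
We have $|\mathcal C|\ll\log(d+c_K+\log(3\nu))$.
\end{prop}
\begin{proof}
Let $N$ be the product of the primes in $\mathcal C$. Let $v$ be a finite place with $\ord_vj_E<0$, and let $p\in\mathcal C$. If $p\nmid\ord_vj_E$, the Tate uniformization shows that $p$ divides the degree of $K_v(E[p])/K_v$. This is impossible, because the normalizer of a Cartan subgroup has order prime to $p$. So $N\mid\ord_vj_E$, and $h_v\ge N(\log2)/d$.

Let $\Lambda_\infty$ and $\Lambda_0$ be the contributions of the infinite and finite places to $\Lambda$. Then
\[
\sum_vh_v^2\ge\frac{\Lambda_\infty^2}d+\frac{N\log2}d\,\Lambda_0.
\]
One of $\Lambda_\infty$ and $\Lambda_0$ is at least $\Lambda/2$. Using \eqref{E:isogeny}, we find that
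\[
\frac\Lambda\nu=\frac1\Lambda\sum_vh_v^2\gg\frac{\min(\Lambda,N)}d\gg\frac{N^{1/4}}{d^2}.
\]
Now apply Lemma \ref{L:compare}.
\end{proof}

\begin{prop}\label{P:borel}
We have $|\mathcal B|\ll\log(d+c_K+\log(s+3))$.
\end{prop}
\begin{proof}
Let $N$ be the product of the primes in $\mathcal B$, and choose a $K$-rational cyclic subgroup $H\subset E$ of order $N$. The curves $E_a=E/H[a]$, for $a\mid N$, are defined over $K$. They all have the same set $\mathcal B$, and their $j$-invariants are non-integral at the same $s$ primes.

Let $v$ be one of these primes. Dividing a Tate curve by a subgroup of prime order $p$ multiplies the valuation of its parameter by $p$ or by $1/p$, according as the subgroup is $\mu_p$ or not. So the positive integers $-\ord_vj(E_a)$ are, in some order, the numbers $e_vb$ with $b\mid N$, where $e_v\ge1$ is the least of them. Their average is at least $\prod_{p\mid N}(p+1)/2\ge N^{1/2}$.

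It follows that some $E_a$ has $\Lambda\ge sN^{1/2}(\log2)/d$. Replace $E$ by this curve. With \eqref{E:isogeny}, we get $\Lambda\gg(s+1)N^{1/4}/d$. Since $\nu\le d+s\le d(s+1)$, Lemma \ref{L:compare} applies and gives the stated bound.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:main}]
Every exceptional prime $p>60d+1$ lies in $\mathcal B\cup\mathcal C$. Combine Propositions \ref{P:cartan} and \ref{P:borel} with the inequality $\nu\le d+s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:oneplace}]
By Mazur's theorem \cite{Maz78}, the primes in $\mathcal B$ are at most $37$. If $h(j_E)<1$, then $s\le1$ and $\nu\le2$. Otherwise $\Lambda\le2h(j_E)$ and some $h_v$ is at least $\theta h(j_E)$, so $\nu\le4/\theta^2$. In both cases, Proposition \ref{P:cartan} gives $|\mathcal C|\ll\log\log(16/\theta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:families}]
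Let $p\ge7$, and suppose that $G$ modulo $p$ contains $\SL_2(\FF_p)$. We recall the argument of \cite[IV.3.4]{Ser68}. The simple group $\PSL_2(\FF_p)$ is not a subquotient of $\prod_{l\ne p}\GL_2(\ZZ_l)$. It is therefore a subquotient of the kernel of the projection of $G$ to this product. That kernel is a closed subgroup of $\GL_2(\ZZ_p)$, so it must contain $\SL_2(\ZZ_p)$. Hence $p$ does not divide the level of $G\cap\SL_2(\Zhat)$.

Consequently, an elliptic curve $E/\QQ$ attached to the given rational point has at least $r-3$ exceptional primes. The corollary follows from Theorem \ref{T:main}.
\end{proof}

\end{document}
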